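\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb CP}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ho}{\mathrm H}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hmu}{\hat\mu}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Multiplicity of closed Reeb orbits near ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

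\begin{abstract}
We show that a contact form on the standard sphere $S^{2n-1}$ has at least $n$ geometrically distinct closed Reeb orbits whenever it is sufficiently $C^0$-close to the contact form of an ellipsoid. The bound is sharp. No convexity or symmetry is required, and the orbits may be degenerate, of any index and arbitrarily short. Thus the multiplicity conjecture holds on a $C^0$-open set of contact forms. The main new tool is a rank theorem for filtered symplectic homology: near a periodic flow, equality in the Smith inequality leaves room for only one long bar.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the number of closed Reeb orbits on the standard contact sphere $S^{2n-1}$, $n\geq2$. The multiplicity conjecture predicts at least $n$ geometrically distinct closed orbits for every contact form, which is the number on an irrational ellipsoid. The conjecture holds for $n=2$; see \cite{CGH}. For $n\geq 3$ it is not known in general whether there is a second orbit. Homology theories produce infinitely many closed orbits, but they do not tell us whether these are iterates of a few simple ones. There are two established ways of excluding this possibility.

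The first is to restrict the indices. Long and Zhu \cite{LZ} proved the conjecture for non-degenerate convex hypersurfaces. Duan, Liu, Long and Wang \cite{DLLW} replaced convexity by a weak index condition, still in the non-degenerate case, and Ginzburg, G\"urel and Macarini \cite{GGM} extended that theorem to prequantization bundles. They also expressed the expectation that non-degeneracy is unnecessary. A recent variant with a condition on the mean indices is in \cite{FZ}. For degenerate flows, the bound $n$ was obtained by \c Cineli, Ginzburg and G\"urel \cite{CGG1} under the much stronger assumption of dynamical convexity.

The second way is to restrict the periods. Ekeland and Lasry \cite{EL} found $n$ closed orbits on a convex hypersurface pinched between spheres of radii $r$ and $R<\sqrt2\,r$. Berestycki, Lasry, Mancini and Ruf \cite{BLMR} treated star-shaped hypersurfaces near an ellipsoid, under an additional bound on the tangent hyperplanes. Floer-theoretic versions are due to Gutt \cite{Gu}, Kerman \cite{Ke}, and Albers, Gutt and Hein \cite{AGH}. In these results pinching gives $n$ closed orbits with nearly equal periods. A further hypothesis is then needed to rule out that they are iterates of one short orbit.

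A $C^0$-small perturbation of a contact form can create closed orbits which are degenerate, have negative index, or have arbitrarily small period. So neither approach covers a $C^0$-neighborhood of any form. Our main result, Theorem \ref{thm:main}, is that \emph{pinching alone suffices}: every ellipsoid has a $C^0$-neighborhood in which the multiplicity conjecture holds. We do not prove the conjecture in general. Our pinching constant is much smaller than that of Ekeland and Lasry, and among the prequantization bundles of \cite{GGM} we treat only those over $\CP^{n-1}$.

The proof starts from an observation in \cite{CGG1}; see also \cite{CGG2}. If there are finitely many simple closed orbits, then the dimension of the filtered symplectic homology $\SH^t$ over $\F_p$ is bounded. Hence the Smith inequality $\dim\SH^t\geq\dim\SH^{t/p}$ is an equality on long intervals. In \cite{CGG1}, dynamical convexity is used to show that this dimension is one. We use instead the rank theorem of Section \ref{sec:rank}, which involves no indices. Near a flow of period one, the groups $\SH^t,\SH^{t+1},\dots,\SH^{t+n}$ are almost isomorphic, but they come with different actions of $\Z/p$. We realize all of these actions in a single family over $\CP^n$. Equality in the Smith inequality makes the homology of the family as large as possible, and then the top class of $\CP^n$ acts on it with rank at least the number of long bars. On the other hand, this class is the Euler class of the bundle of phase spaces, and we show that it acts with rank at most one.

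The last step is modeled on the bound of Kislev and Shelukhin \cite{KS} for the length of bars, in the generating function form due to Allais \cite{Al}. Playing such a bound against the Smith inequality is the idea of Shelukhin's proof of the Hofer--Zehnder conjecture \cite{Sh}. Those arguments concern Hamiltonian diffeomorphisms of the base, that is, contact flows with an exact circle symmetry. Our family replaces this symmetry. Its parameter space is Givental's space of polynomial loops \cite{Gi}.

The results are stated in Section \ref{sec:results}. Section \ref{sec:prelim} covers symplectic homology and generating functions. The rank theorem is proved in Section \ref{sec:rank} and the main theorems in Section \ref{sec:proofs}.

\section{Main results}
\label{sec:results}

\subsection{Multiplicity near ellipsoids}
All contact forms below are $C^\infty$ and support the standard co-oriented contact structure on $S^{2n-1}$, $n\geq 2$. The ratio of two such forms is a positive function. For an ellipsoid $E=\{\pi\sum\kappa_j|z_j|^2\leq1\}\subset\C^n$, let $\alpha_E$ be the form induced on the sphere by radial projection.

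\begin{theorem}
\label{thm:main}
For every ellipsoid $E$ there is $\delta_E>0$ such that each contact form $\alpha$ with
\[
\max(\alpha/\alpha_E)<(1+\delta_E)\min(\alpha/\alpha_E)
\]
has at least $n$ geometrically distinct closed Reeb orbits. If it has only finitely many, then $n$ of them have pairwise incommensurable periods. For the round ball one can take $\delta_E=1/(100n^5)$.
\end{theorem}

Orbits with incommensurable periods stay distinct in a finite quotient. Hence the same lower bound holds near the form $\alpha_E$ on any quotient of the sphere by a finite group of unitary symmetries of $E$ acting freely. This includes all prequantization bundles over $\CP^{n-1}$.

\subsection{Flows with finitely many closed orbits}
Theorem \ref{thm:main} follows from a more precise statement. Fix positive integers $\nu_1,\dots,\nu_n$, let $\alpha_0$ be the form of the ellipsoid with $\kappa_j=\nu_j$, and set
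\begin{equation}
\label{eq:constants}
\nu=\nu_1+\dots+\nu_n,\qquad \delta=\frac1{100n^4\nu},\qquad \Lambda=20n^3\nu .
\end{equation}
For a closed orbit $x$, not necessarily simple, let $\cA(x)$ be its period, $\hmu(x)$ its mean index, and $\rho(x)=\hmu(x)/\cA(x)$. We call $x$ \emph{slow} if $\rho(x)\leq\Lambda$ and \emph{fast} otherwise. For comparison, all orbits of $\alpha_0$ have $\rho=2\nu$. We call $x$ \emph{visible} if its local equivariant symplectic homology $\CH(x)$ over $\Q$ is non-zero. For instance, good non-degenerate orbits are visible. Denote by $c_k$, $k\geq1$, the Gutt--Hutchings capacities of the star-shaped domain determined by $\alpha$.

\begin{theorem}
\label{thm:structure}
Assume that $1<\alpha/\alpha_0<1+\delta$ and that $\alpha$ has finitely many simple closed Reeb orbits.
\begin{itemize}
\item[(i)] The slow visible closed orbits can be listed as $x_1,x_2,\dots$ so that $\cA(x_k)=c_k$ and $\CH(x_k)$ is one-dimensional, concentrated in degree $n-1+2k$. They all have the same ratio $\rho(x_k)>0$.
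\item[(ii)] There are $n$ simple closed orbits with pairwise incommensurable periods.
\end{itemize}
\end{theorem}

Part (i) gives a statement of Hofer--Zehnder type, in which one unexpected orbit forces infinitely many.

\begin{corollary}
Assume that $1<\alpha/\alpha_0<1+\delta$. Then $\alpha$ has infinitely many simple closed orbits if it has a slow good non-degenerate closed orbit whose Conley--Zehnder index is not one of $n+1,n+3,\dots$. The same is true if it has an isolated visible closed orbit with non-positive mean index.
\end{corollary}

\section{Preliminaries}
\label{sec:prelim}

\subsection{Conventions}
Let $V=\C^n$, with real inner product $\langle\cdot,\cdot\rangle$ and Hamiltonian vector fields $X_G=i\nabla G$. A function is \emph{homogeneous} if it is positively homogeneous of degree two and smooth outside the origin. A contact form $\alpha$ corresponds to a positive homogeneous Hamiltonian $H$, whose flow $\varphi_t$ is the Reeb flow on the boundary of $W=\{H\leq1\}$. Let $\cS$ be the set of periods of closed Reeb orbits. The form $\alpha_0$ corresponds to $H_0=\pi\sum\nu_j|z_j|^2$. Its flow $R_t$ is unitary and $R_1=\id$. Throughout we assume that
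\begin{equation}
\label{eq:pinch}
H<H_0<\lambda H\quad\text{on }V\setminus0,\qquad \lambda=1+\delta,
\end{equation}
and we set $\eps=2n\delta$. Note that $\eps\Lambda=2/5$.

\subsection{Filtered and local symplectic homology}
For a field $\F$ and $t\in(0,\infty)\setminus\cS$, let $\SH^t=\SH^t(W;\F)$ be the filtered symplectic homology, graded so that it is $\F$ in degree $n$ for small $t$. Let $\CH^t$ be the filtered positive $S^1$-equivariant symplectic homology over $\Q$. Both are persistence modules. Assuming that there are finitely many simple closed orbits, we use the following known facts; see \cite{CGG1,GG2} for detailed accounts.

\begin{itemize}
\item[(H1)] The space $\SH^t$ is the homology of a finite complex defined over $\Z$. The cone of the map $\SH^{a-}\to\SH^{a+}$ has homology $\bigoplus_{\cA(x)=a}\SH(x;\F)$. The local homology $\SH(x;\F)$ is supported in $[\hmu(x)-n+1,\,\hmu(x)+n]$.

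\item[(H2)] The lengths of the bars of $\SH^t$ are bounded by a constant independent of $\F$; see \cite{GS}.

\item[(H3)] The dimension of $\SH(x;\F)$ is bounded independently of $x$ and $\F$. Indeed, it is at most twice the dimension of the local Floer homology of the return map \cite{Mc}. By \cite{GG1}, the latter is that of one of finitely many iterates, and so is bounded by the number of fixed points of a perturbation of one of them.

\item[(H4)] The analogue of (H1) holds for $\CH^t$, with $\CH(x)$ supported in $[\hmu(x)-n+1,\,\hmu(x)+n-1]$. Moreover, $\SH_j(x;\Q)\cong\CH_j(x)\oplus\CH_{j-1}(x)$.

\item[(H5)] The module $\CH^t$ has one infinite bar in each degree $n-1+2k$, $k\geq1$, and no other infinite bars. This bar begins at $c_k$, and $c_k^0\leq c_k\leq\lambda c_k^0$. Here $c^0_k\geq k/\nu$ is the $k$th smallest of the numbers $l/\nu_j$, $l\in\N$, listed with multiplicity. The endpoints $a<a'$ of any finite bar satisfy $a'\leq\lambda a$.
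\end{itemize}

Property (H5) follows from \eqref{eq:pinch} and the transfer maps of \cite{GH}. The map $\CH^t\to\CH^{\lambda t}$ factors through the homology of an ellipsoid, whose barcode has no finite bars.

\subsection{Generating functions}
\label{sec:gf}
We use the broken trajectory functions of Chaperon; see \cite{Al,Th} for the homogeneous case. A \emph{path} is the flow $\psi^\theta$, $\theta\in[0,1]$, of a time-dependent homogeneous Hamiltonian $G$. Let $m$ be odd and so large that the steps $\sigma_k=\psi^{k/m}(\psi^{(k-1)/m})^{-1}$ are Lipschitz close to the identity. For a compact family of paths we use the same $m$ throughout. There are unique homogeneous functions $g_k$, with Lipschitz gradients, such that $\sigma_k(z)-z=i\nabla g_k\big((z+\sigma_k(z))/2\big)$. For a unitary map $U$, define a $C^1$ function on $V^m$ by
\begin{equation}
\label{eq:F}
F(v)=\sum_{k=1}^m\Big(\tfrac12\langle iv_k,v_{k+1}\rangle-g_k(w_k)\Big),\qquad w_k=\frac{v_k+v_{k+1}}2,\quad v_{m+1}=Uv_1 .
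\end{equation}
Unless stated otherwise, $U=\id$. Define $z_k$ by $z_k+\sigma_k(z_k)=2w_k$. Then
\begin{equation}
\label{eq:grad}
\p F/\p v_k=-i\big(z_k-\sigma_{k-1}(z_{k-1})\big),
\end{equation}
where $\sigma_0(z_0)$ stands for $U^{-1}\sigma_m(z_m)$. If $-1$ is not an eigenvalue of $U$, then $v\mapsto w$ is invertible, and the critical points of $F$ correspond to the solutions of $\psi^1(z)=Uz$. We set
\[
N=\{F<0\},\qquad X(F)=\Ho_*(V^m,N;\F).
\]
This group does not change under deformations of $F$ without non-zero critical points.

Consider a family of paths $\psi_s$, and let $h_s$ be the homogeneous Hamiltonian generating $s\mapsto\psi^1_s$. Then
\begin{equation}
\label{eq:var}
h_s(\psi_s^1z)=\int_0^1\p_sG_s(\theta,\psi^\theta_sz)\,d\theta .
\end{equation}
By the Hamilton--Jacobi equation for the $g_k$, we have $\p_sF=-h_s(z)$ at the critical point corresponding to a fixed point $z$.

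For a family over a compact manifold, call a vector field on the base \emph{positive} if the derivative of $F$ along it is negative at every non-zero fiberwise critical point. \emph{A positive vector field lifts to a vector field whose forward flow preserves $N$.} Indeed, on the unit sphere bundle we need a lift along which $F$ strictly decreases at all points of $\{F=0\}$. At a fiberwise critical point any lift will do, and elsewhere we can add a vertical vector. We patch by a partition of unity and extend homogeneously.

Let $F_t$ and $N_t$ correspond to the path $\varphi_{t\theta}$. The function $F_t$ decreases with $t$, so we have maps $X(F_t)\to X(F_{t'})$ for $t<t'$.

\begin{proposition}
\label{prop:compare}
For $t\notin\cS$ with $t/m$ small, there are isomorphisms $X_{*+nm}(F_t)\cong\SH^t_*$ commuting with the maps induced by increasing $t$.
\end{proposition}

\begin{proof}
We use the theorem of Viterbo \cite{Vi}; see also \cite{MO}. For a Hamiltonian on $V$ which is constant outside a compact set, it identifies the Floer homology in an action window, up to a shift of degree, with the homology of the corresponding pair of sublevel sets of a generating function. Monotone continuation maps correspond to inclusions.

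Take $K=\kappa(H)$, where $\kappa$ is constant near $0$ and near $\infty$, convex on $[0,\eta]$, equal to the identity on $[\eta,R]$, and concave on $[R,\infty)$. The Hessian of $K$ can be bounded independently of $\eta$ and $R$. Since $t\notin\cS$, the one-periodic orbits of $tK$ lie either in $\{H\leq\eta\}$, with action $O(\eta)$, or in $\{H\geq R\}$, with action below $-cR$ for some $c>0$. Take $\eta$ small and $R$ large. Then Floer trajectories in the action window $(-1,1)$ stay in $\{H<R\}$, so the Floer homology of $tK$ in this window is $\SH^t$.

On a ball of radius comparable to $\sqrt R$, the function \eqref{eq:F} of $tK$ is $C^1$-close to $F_t$, and $|\nabla F_t(v)|\geq c|v|$. So its gradient lines joining critical points in the window stay near the origin, and its homology in the window is $X(F_t)$. Both identifications respect increasing $t$. For small $t$, the group $X(F_t)$ is concentrated in degree $nm+n$, which determines the shift.
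\end{proof}

\subsection{Twisting, continuation and iteration}
Let $F_{t,a}$ be the function of the path $R_{-a\theta}\varphi_{t\theta}$ with $U=R_{-a}$. Thus $F_{t,0}=F_t$.

\begin{lemma}
\label{lem:twist}
Let $t\notin\cS$. If $-1$ is not an eigenvalue of $R_a$, then $X(F_{t,a})\cong X(F_t)$ up to a shift of degree. In particular, $X_d(F_{t,1})\cong X_{d+2\nu}(F_t)$.
\end{lemma}

\begin{proof}
For such $a$ there are no non-zero critical points. So we only need to cross a value $a_0$ at which $-1$ is an eigenvalue. Expand $v$ in the modes $v_k=e^{ik\gamma}v_0$, where $v_0$ lies on a coordinate axis and $e^{im\gamma}$ is the corresponding eigenvalue of $U$. In terms of $w$, the first sum in \eqref{eq:F} is $\sum\tan(\gamma/2)|\hat w_\gamma|^2$. Hence, in unitary coordinates $w=(w',w'')$ depending continuously on $a$,
\[
F_{t,a}=f_a(w',w'')+\sum\nolimits_l b_l(a)|w''_l|^2 .
\]
Here $w''$ collects the modes with $\gamma=\pi$ at $a_0$, and $f_a$ is continuous through $a_0$, with Lipschitz gradient. The coefficients $b_l$ tend to $-\infty$ as $a\uparrow a_0$ and to $+\infty$ as $a\downarrow a_0$.

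We have $F_{t,a_0}(v)=f_{a_0}(w',0)$. By \eqref{eq:grad}, the function $f_{a_0}(\cdot,0)$ has no non-zero critical points. For $a\neq a_0$ near $a_0$, the same holds for $f_a(w',\mu w'')+\sum b_l|w_l''|^2$, $\mu\in[0,1]$: the equation for $w''$ gives $|w''|\ll|w'|$, and then the equation for $w'$ gives $w'=0$. So $X(F_{t,a})$ is the homology of $f_{a_0}(\cdot,0)$ shifted by the index of $\sum b_l|w_l''|^2$. The degree thus drops by $2\dim_\C w''$ at $a_0$, and by $2\nu$ in total over $[0,1]$.
\end{proof}

Let $\psi_\tau$, $\tau\in[0,1]$, be a family of paths with $\psi_0^\theta=\varphi_{T\theta}$ for which $\p_\tau$ is positive. The lifted flow deforms the total pair over $[0,1]$ into the fiber over $\tau=1$. This defines a \emph{continuation map} from $X(F_T)$ to the homology of that fiber.

\begin{lemma}
\label{lem:factor}
Assume that $h_\tau(\psi^1_\tau z)\leq c(\tau)H(z)$ whenever $H(\psi_\tau^1z)=H(z)$, where $c\geq0$ is smooth and $\int_0^1c\,d\tau<\eps$. Then $X(F_T)\to X(F_{T+\eps})$ factors through the continuation map.
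\end{lemma}

\begin{proof}
Consider the paths $\varphi_{r\theta}\psi_\tau^\theta$, $0\leq r\leq\eps$. At a fixed point $z$ of $\varphi_r\psi^1_\tau$ we have $H(\psi^1_\tau z)=H(z)$, $\p_rF=-H(z)$ and $\p_\tau F=-h_\tau(\psi_\tau^1z)$. So $-\p_\tau+(c+c')\p_r$ is positive, where $c'=\eps-\int c$. In time $\tau$, its lifted flow takes the fiber over $(\tau,0)$ to a fiber over $(0,r)$ with $r\leq\eps$. There $N=N_{T+r}\subset N_{T+\eps}$. This gives a map from the total pair over $[0,1]\times0$ to $(V^m,N_{T+\eps})$ which is the inclusion over $\tau=0$.
\end{proof}

\begin{corollary}
\label{cor:shift}
If $t$, $t+\eps$, $t+\lambda\notin\cS$, then $\SH_d^t\to\SH_d^{t+\eps}$ factors through $\SH_{d+2\nu}^{t+\lambda}$.
\end{corollary}

\begin{proof}
Take $\psi^\theta_\tau=R_{-\tau\theta}\varphi_{(t+\lambda\tau)\theta}$. Then $h_\tau=\lambda H\circ R_\tau-H_0$, and $0<h_\tau\leq\delta\lambda H$ by \eqref{eq:pinch}. The function at $\tau=1$ is $F_{t+\lambda,1}$. Apply Lemmas \ref{lem:factor} and \ref{lem:twist}.
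\end{proof}

An integer $l\geq 1$ is \emph{admissible} for a closed orbit $x$ if no Floquet multiplier of $x$ other than $1$ is an $l$th root of unity. The next lemma is the classical argument of Gromoll and Meyer \cite{GM}; cf.\ \cite{HHM}.

\begin{lemma}
\label{lem:iter}
Assume that there are finitely many simple closed orbits. If $l$ is odd and admissible for $x$, then $\CH(x^l)\cong\CH(x)$ up to an even shift of degree.
\end{lemma}

\begin{proof}
By (H4) it suffices to prove this for $\SH(x;\Q)$. Multiply $H$ by a function which is close to $1$ and constant near $x$. In this way we can make $x$ and $x^l$ the only closed orbits with their periods, without changing their local homology.

The equation $F_\tau(v)=0$ defines a function $\tau$ on an open subset of the unit sphere in $V^m$. Its critical set on the level $\cA(x)$ is a circle, near which $\tau$ is smooth. By Proposition \ref{prop:compare}, $\SH(x;\Q)$ is the local homology of $\tau$ at this circle, up to a shift.

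Let $\tau'$ be the analogous function for $x^l$, with $lm$ steps. It is invariant under the cyclic shift action of $\Z/l$. On the fixed sphere, which contains its critical circle, it equals $l\tau$. The null space of the Hessian of $F$ corresponds to the fixed vectors of the linearized flow. So, by admissibility, $\tau'$ is non-degenerate in the directions normal to the fixed sphere. The Morse lemma with parameters gives $\tau'=l\tau+Q$ near the circle, where $Q$ is a non-degenerate invariant quadratic form on the normal bundle. The group $\Z/l$ acts on the negative bundle of $Q$ without non-zero fixed vectors. Since $l$ is odd, this bundle is complex. The Thom isomorphism now proves the lemma, because the difference $nlm-nm$ of the grading shifts is also even.
\end{proof}

\section{The rank theorem}
\label{sec:rank}

\subsection{The statement}
In this section $\F=\F_p$, where $p>\nu$ is a prime. In particular, $p$ is odd and $p>n$. The number of closed orbits is arbitrary.

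\begin{theorem}
\label{thm:rank}
Let $T>0$ and $t_j=T+j\lambda$. Assume that $T+\eps,t_0,\dots,t_n\notin\cS$ and
\begin{equation}
\label{eq:smith-eq}
\dim\SH^{t_j}=\dim\SH^{t_j/p}\quad\text{for } j=0,\dots,n.
\end{equation}
Then the map $\SH^T\to\SH^{T+\eps}$ has rank at most one.
\end{theorem}

\subsection{A family of paths over $\CP^n$}
Let $P=\CP^n$ be the projective space of polynomials $f(z)$ of degree at most $n$. A complex number $\zeta=s+i\theta$ acts on polynomials by $(\zeta\cdot f)(z)=f(e^{2\pi\zeta}z)$. Set
\[
\Sigma=\{[f]\mid f(1)=0\},\qquad\Gamma=\{[1-\tau+\tau z^n]\mid0\leq\tau\leq1\}.
\]
For a fixed $f$, we regard a function on $P$ as a function on the cylinder $\R\times\R/\Z$ via $(s,\theta)\mapsto[\zeta\cdot f]$. On this cylinder, away from the zeros of $f$, write $f(e^{2\pi\zeta})=|f|e^{2\pi i\vartheta}$ with $\vartheta\in\R/\Z$.

\begin{lemma}
\label{lem:cutoff}
There are smooth functions $b\colon P\to[0,1]$ and $\chi\colon P\to\R$ such that $b=0$ near $\Sigma$, $b=1$ on $\Gamma$ and at the monomials, and the following holds on every cylinder:
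\begin{itemize}
\item[(a)] the closed form $\beta=d\theta-d\chi$ vanishes wherever $b<1$;
\item[(b)] locally, $b$ is a non-decreasing function of $|f|$.
\end{itemize}
\end{lemma}

\begin{proof}
A point $[f_0]\in\Sigma$ is not a monomial, so the action of $\C$ is locally free there. Choose a small closed disk $D\subset\C$ centered at $0$ and a slice $S\ni f_0$ consisting of polynomials. We require that $(\zeta,g)\mapsto[\zeta\cdot g]$ embed $D\times S$ onto a neighborhood of $[f_0]$, and that $g(e^{2\pi\zeta})\neq0$ on $\p D\times S$. Let $\kappa\geq0$ be a compactly supported function on $S$ with $\kappa(f_0)>0$. Extend the functions $\kappa(g)$, $\kappa(g)\operatorname{Im}\zeta$ and $\kappa(g)|g(e^{2\pi\zeta})|^2$ by zero to $P$. They are smooth near $\Sigma$.

Take finitely many such boxes, indexed by $a$, with $\sum\kappa_a>0$ on $\Sigma$. Near $\Sigma$ put
\[
\chi=\frac{\sum\kappa_a\operatorname{Im}\zeta_a}{\sum\kappa_a},\qquad
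\varrho=\sum\kappa_a\,|g_a(e^{2\pi\zeta_a})|^2 .
\]
Along the orbits the $\kappa_a$ are locally constant. So $d\chi=d\theta$, and $\varrho$ is locally a positive constant multiple of $|f|^2$. Extend $\chi$ to $P$, keeping it unchanged near $\Sigma$. Let $b$ be a non-decreasing function of $\varrho$, equal to $0$ near $\varrho=0$ and to $1$ for $\varrho\geq c$, extended by $1$ to the rest of $P$. For small $c>0$ all requirements are met.
\end{proof}

The function $\frac1{2\pi}\log|f|+i\vartheta$ is holomorphic in $\zeta$. So (b) gives
\[
db\wedge d\vartheta=J\,ds\wedge d\theta,\qquad J\geq0,
\]
with $J>0$ wherever $db\neq0$. Define homogeneous Hamiltonians $K$ and $G$, depending on $(s,\theta)$, by
\begin{equation}
\label{eq:conn}
K\,ds+G\,d\theta=b\,(\lambda H\circ R_\vartheta-H_0)\,d\vartheta+T\,(H\circ R_\vartheta)\,\beta .
\end{equation}
This form vanishes near the zeros of $f$, so it is smooth. Let $\psi_f$ be the path generated by $G(0,\theta)$. Then $G(s,\theta)$ generates $\psi_{s\cdot f}$.

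The substitution $y=R_\vartheta x$ transforms \eqref{eq:conn} into
\begin{equation}
\label{eq:conn-y}
H_b\,d\vartheta+TH\beta,\qquad\text{where } H_b=(1-b)H_0+b\lambda H .
\end{equation}
By (a), both components of \eqref{eq:conn-y} are multiples of $H_b$ at each point of the cylinder, so they Poisson commute. The curvature $\Omega=\p_sG-\p_\theta K-dK(X_G)$ is invariant under the substitution. Hence $\Omega=J\cdot(\lambda H-H_0)(y)$. By \eqref{eq:var}, for every solution $x(\theta)$ of the Hamiltonian $G(s,\cdot)$ we have
\begin{equation}
\label{eq:curv}
h_s(x(1))=\int_0^1J\cdot(\lambda H-H_0)(y(\theta))\,d\theta+K(s,0,x(1))-K(s,0,x(0)).
\end{equation}

Let $F(f,v)$ be the function \eqref{eq:F} of $\psi_f$, with $m$ an odd multiple of $p$. If $c=|c|e^{2\pi ia}$, then $\psi_{cf}=R_{-a}\psi_fR_a$, and so $F(cf,R_{-a}v)=F(f,v)$. Thus $F$ is a function on a Hermitian vector bundle $\cV\to P$ with fiber $V^m$. Write $\cV=\cV_0\oplus\cV_1$, where $\cV_0$ corresponds to the variable $v_1$. The Euler class $e$ of $\cV_0$ is $\pm\nu_1\cdots\nu_n$ times the generator of $\Ho^{2n}(P)$. It is non-zero since $p>\nu$. Again let $N=\{F<0\}\subset\cV$.

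For $f=z^j$ we have $b=1$, $\beta=d\theta$ and $\vartheta=j\theta$. Therefore
\begin{equation}
\label{eq:monomial}
\psi_{z^j}^\theta=R_{-j\theta}\varphi_{t_j\theta},\qquad F(z^j,\cdot)=F_{t_j,j}.
\end{equation}

\begin{lemma}
\label{lem:positive}
The vector field generating the flow $[f]\mapsto[s\cdot f]$ is positive. Furthermore, the continuation map along $\Gamma$ has rank at least that of $\SH^T\to\SH^{T+\eps}$.
\end{lemma}

\begin{proof}
Suppose that $b\equiv1$ on a circle $s=\mathrm{const}$. By \eqref{eq:conn-y}, $y(1)=\varphi_{t_j}(y(0))$, where $j\in\{0,\dots,n\}$ is the winding number of $f$ on the circle. So there are no non-zero periodic solutions. Otherwise $b$ is non-constant on the circle, by (a) and $\oint\beta=1$. Then $J>0$ somewhere, and \eqref{eq:curv} is positive for every non-zero periodic solution. This proves the first assertion.

The interior of $\Gamma$ is the flow line of $f=1+z^n$. On the line $\theta=0$ we have $b=1$ and $\vartheta=0$, so $K(s,0,\cdot)$ is a multiple of $H$. Thus the boundary terms in \eqref{eq:curv} cancel if $H(x(1))=H(x(0))$. Since $y$ is moved by multiples of $X_{H_b}$,
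\[
\frac{d}{d\theta}H_b(y)=\p_\theta b\cdot(\lambda H-H_0)(y),\qquad 0\leq\lambda H-H_0\leq\delta H_b .
\]
(Near a zero of $f$, the quantity $H_b(y)=H_0(x)$ is constant.) Each circle splits into $2n$ arcs on which $|f|$, and hence $b$, is monotone. Therefore $H_b(y(\theta))\leq e^{2n\delta}\lambda H(x(0))$, and
\[
h_s(x(1))\leq\delta\lambda e^{2n\delta}\Big(\int_0^1J\,d\theta\Big)H(x(0)).
\]
The function $J$ has compact support, and $\iint J\,ds\,d\theta=n$ by Stokes' formula. Since $n\delta\lambda e^{2n\delta}<\eps$, Lemma \ref{lem:factor} applies.
\end{proof}

\subsection{The action of the Euler class}
By positivity, $0$ is a regular value of $F$ on the unit sphere bundle of $\cV$.

\begin{lemma}
\label{lem:euler}
Multiplication by $e$ on $\Ho^*(\cV,N)$ has rank at most one.
\end{lemma}

\begin{proof}
Let $\cW=\cV_0\oplus\cV_1\oplus\cV_1$, with the two projections $\pi_1,\pi_2\colon\cW\to\cV$ and the diagonal $\iota\colon\cV\to\cW$. Set
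\[
\Phi=F\circ\pi_1-F\circ\pi_2,\qquad Z=\{\Phi\geq\eta|\cdot|^2\}.
\]

\emph{Step 1. For small $\eta>0$, the map $\iota^*\colon\Ho^*(\cW,\cW\setminus Z)\to\Ho^*(\cV,\cV\setminus0)$ is an isomorphism.}

Work in one fiber. Since $m$ is odd, $v_1$ is the alternating sum of the $w_k$. By \eqref{eq:grad}, $z_1-v_1$ is therefore a linear combination of the components of $\nabla F(v)$. Also, $z_k$ is determined by $z_{k-1}$ and $\nabla F(v)$. So $v$ is a Lipschitz function of $(v_1,\nabla F(v))$. At a point $(v_1,\xi,\xi')$ of $\cW$ this gives $|\xi-\xi'|\leq C|\nabla\Phi|$. As $\nabla F$ is Lipschitz,
\[
|\Phi|\leq|\p_\xi F(v_1,\xi')|\,|\xi-\xi'|+C|\xi-\xi'|^2\leq C'|\nabla\Phi|^2 .
\]
At a critical point of $\Phi$ on the unit sphere, $|\nabla\Phi|=2|\Phi|$. So $\Phi$ has no critical values in $(0,1/4C')$ on the unit sphere of the fiber.

The same bound holds uniformly for the paths $\theta\mapsto\psi_f^{\mu\theta}$, $\mu\in[0,1]$. Hence, for small $\eta$, the sets $\cW\setminus Z$ form a fibration over $P\times[0,1]$, and it suffices to treat one fiber at $\mu=0$. There $F=Q(\xi-(v_1,\dots,v_1))$, where $Q$ is a non-degenerate quadratic form. So $\Phi$ is a quadratic form whose non-positive eigenspace has the dimension of $V^m$. The complement of $Z$ retracts to this eigenspace minus the origin. The diagonal has the same dimension and $\Phi$ vanishes on it, so it projects isomorphically onto the eigenspace. This completes Step 1.

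\emph{Step 2.} Let $Z_\pm=\{\pm F\geq\eta|\cdot|^2\}\subset\cV$. For small $\eta$ we have $\Ho^*(\cV,N)\cong\Ho^*(\cV,\cV\setminus Z_+)$. By Poincar\'e--Lefschetz duality for the disk bundle, the cup product
\[
\Ho^*(\cV,\cV\setminus Z_+)\otimes\Ho^*(\cV,\cV\setminus Z_-)\to\Ho^*(\cV,\cV\setminus0)
\]
followed by integration is a perfect pairing.

Suppose that $e$ acts with rank at least two. Choose homogeneous classes $x_1,x_2$ with $ex_1$, $ex_2$ linearly independent and $\deg x_1\leq\deg x_2$. Choose homogeneous classes $y_1,y_2$ with $\int ex_iy_j=\delta_{ij}$, normalizing the integral so that $\int e\Theta=1$ for the Thom class $\Theta$ of $\cV$. Then $x_1y_1=x_2y_2=\Theta$. The class $x_1y_2$ has degree at most $\deg\Theta$ and $\int ex_1y_2=0$, so $x_1y_2=0$.

The class $\pi_1^*x_1\cdot\pi_2^*y_2$ is supported in $Z$, and its restriction to the diagonal is $x_1y_2$. By Step 1 it vanishes in $\Ho^*(\cW,\cW\setminus Z)$. The class $\pi_2^*x_2\cdot\pi_1^*y_1$ is supported in $\{\Phi\leq-\eta|\cdot|^2\}$, which meets $Z$ only in the zero section. So in $\Ho^*(\cW,\cW\setminus0)$ we get
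\[
0=(\pi_1^*x_1\cdot\pi_2^*y_2)(\pi_2^*x_2\cdot\pi_1^*y_1)=\pm\,\pi_1^*\Theta\cdot\pi_2^*\Theta .
\]
The product on the right contains the Thom class of $\cV_0$ twice. It therefore equals $e$ times the Thom class of $\cW$, which is non-zero. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rank}}
Let $\mathbf H=\Ho_*(\cV,N)$, and let $X^j$ be the homology of the fiber over $[z^j]$. By \eqref{eq:monomial}, Lemma \ref{lem:twist} and Proposition \ref{prop:compare}, $\dim X^j=\dim\SH^{t_j}$.

The flow on $P$ is the gradient flow of the Morse function $\sum j|a_j|^2/\sum|a_j|^2$, where $f=\sum a_jz^j$. Its critical points are the monomials. Filter $P$ by the superlevel sets $P_j$ at the levels $j-1/2$. The lifted flow preserves $N$ and the sets $\cV|_{P_j}$. Near $[z^j]$ the pair $(\cV,N)$ is a product, since there are no non-zero fiberwise critical points there. The flow deforms $P_j$ into the union of $P_{j+1}$ and a small handle centered at $[z^j]$. Therefore
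\[
\Ho_*\big(\cV|_{P_j},\,N|_{P_j}\cup\cV|_{P_{j+1}}\big)\cong X^j_{*-2(n-j)},
\]
and so $\dim\mathbf H\leq\sum_j\dim\SH^{t_j}$.

The group $\Z/p$ acts on $\cV$ by $(f,(v_k))\mapsto\big((i/p)\cdot f,(v_{k+m/p})\big)$, preserving $F$. Since $p>n$, its fixed points on $P$ are the monomials. Over $[z^j]$ the fixed vectors are those with $v_{k+m/p}=R_{-j/p}v_k$. On them $F=pF_{t_j/p,\,j/p}$, where the latter function has $m/p$ steps. As $p$ is odd, Lemma \ref{lem:twist} applies, and the classical Smith inequality \cite[Ch.~III]{Br} gives
\[
\dim\mathbf H\geq\sum\nolimits_j\dim\SH^{t_j/p}.
\]

By \eqref{eq:smith-eq} the two bounds agree. Hence all connecting maps of the filtration vanish. In particular, the inclusion of the fiber over $[z^n]$ induces an injection $X^n\to\mathbf H$. Likewise, the map $\mathbf H\to X^0$ to the last graded piece, which is intersection with the fiber over $[1]$, is onto.

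The class $e$ is a non-zero multiple of the Poincar\'e dual of the point $[1]$. So, up to a non-zero factor, cap product with $e$ is the intersection map $\mathbf H\to X^0$ followed by the map $X^0\to\mathbf H$ induced by the inclusion of the fiber. The latter is the continuation map $X^0\to X^n$ along $\Gamma$ followed by $X^n\to\mathbf H$. Thus the rank of $e$ on $\mathbf H$ equals the rank of the continuation map. Lemmas \ref{lem:positive} and \ref{lem:euler} finish the proof. \qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:structure}}
\label{sec:proofs}

Until Section \ref{sec:last} we assume \eqref{eq:pinch} and that the simple closed orbits are $\gamma_1,\dots,\gamma_r$, with periods $a_1,\dots,a_r$. Let $q$ be an even common multiple of the orders of all roots of unity among their Floquet multipliers. Every positive integer $l\equiv\pm1\pmod q$ is odd and admissible for every closed orbit.

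\subsection{Long intervals with one slow bar}
By (H1)--(H3), there are constants $D_0$ and $C$, independent of the field, with two properties. First, $\dim\SH^t\leq D_0$. Second, $\SH^t$ and the local homology of orbits of period $t$ are supported within distance $C$ of the numbers $\rho(\gamma_i)t$. For large $t$, the space $\SH^t$ therefore splits by degree into \emph{clusters}, one for each distinct value of $\rho$. The \emph{slow part} is the sum of the clusters with $\rho\leq\Lambda$.

\begin{lemma}
\label{lem:interval}
For every $L>0$ there are a prime $p>\nu$ and an interval $I$ of length $L$ such that the following holds over $\F_p$, for all $t<t'$ in $I\setminus\cS$.
\begin{itemize}
\item[(a)] We have $\dim\SH^t=\dim\SH^{t/p}$.
\item[(b)] Each cluster has constant dimension on $I$. The ranges of degrees occupied by different clusters on $I$ are more than $2\nu+2$ apart.
\item[(c)] Let $\sigma(t)$ be the sum of the degrees of a homogeneous basis of the slow part. Then $\sigma(t')-\sigma(t)$ is at least the dimension of the kernel of $\SH^t\to\SH^{t'}$ on the slow part.
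\end{itemize}
\end{lemma}

\begin{proof}
Every interval of length $\min a_i$ contains an interval of length $c=\min a_i/(r+2)$ disjoint from $\cS$. Choose $p>\nu$ with $pc>(rD_0+1)L$. For $m$ an odd multiple of $p$, the group $\Z/p$ acts on $(V^m,N_t)$ by cyclic shifts, with fixed pair $(V^{m/p},N_{t/p})$. The Smith inequality gives $\dim\SH^t\geq\dim\SH^{t/p}$.

The dimension attains its maximum on some interval $I_0$ disjoint from $\cS$. Hence it is maximal on $p^MI_0\setminus\cS$ for all $M$. For large $M$, pick an interval $I_1\subset p^MI_0$ of length $c$ disjoint from $\cS$. Then (a) holds on $pI_1$. If $M$ is large enough, the ranges of degrees of the clusters on $pI_1$ are as far apart as we wish.

Let $t<t'$ lie in $pI_1\setminus\cS$, and let $B_j(t)=\sum_{i\leq j}\dim\SH_i^t$. We claim that
\begin{equation}
\label{eq:B}
B_j(t)-B_j(t')\geq\dim\ker\big(\SH_j^t\to\SH_j^{t'}\big).
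\end{equation}
Equality holds in the Smith inequality for $(V^m,N_t)$. By \cite[Ch.~VII, \S1]{Br}, the $\Z/p$-equivariant cohomology of this pair then surjects onto its ordinary cohomology, injects into the equivariant cohomology of the fixed pair, and has dimension $B_j(t)$ in degree $j+nm$. The same is true for $t'$. The two fixed pairs have the same cohomology, because $I_1\cap\cS=\emptyset$. So the restriction from $t'$ to $t$ is injective in equivariant cohomology. In degree $j+nm$ its cokernel has dimension $B_j(t)-B_j(t')$ and surjects onto the cokernel of the restriction in ordinary cohomology. This proves \eqref{eq:B}.

Taking $j$ between two clusters, we see that the total dimension of the clusters below a given one is non-increasing on $pI_1$. These functions jump at most $rD_0$ times altogether. So there is a subinterval $I$ of length $L$ on which (b) holds. Summing \eqref{eq:B} over the range of degrees of each slow cluster gives (c).
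\end{proof}

Next we find one slow visible orbit. By (H4) and (H5), for each $k$ there is an orbit of period $c_k\geq k/\nu$ with non-zero $\CH_{n-1+2k}$. Its ratio $\rho$ is at most $2\nu(k+n-1)/k$. Since $\rho$ takes finitely many values, one of these orbits has $\rho\leq2\nu$. Call it $x_*$.

\begin{proposition}
\label{prop:one}
There are arbitrarily long intervals $I$ on which the slow part of $\SH^t(W;\Q)$ is one-dimensional. Its degree $d(t)$ changes only at the periods of slow visible orbits. Each such period $a\in I$ belongs to exactly one slow visible orbit $x$. For this orbit, $\rho(x)=\rho(x_*)$, the space $\CH(x)$ is $\Q$ in degree $d(a-)+1$, and $d(a+)=d(a-)+2$.
\end{proposition}

\begin{proof}
Take $p$ and $I$ from Lemma \ref{lem:interval}, with $L$ large, and let $D$ be the dimension of the slow part over $\F_p$. Choose a generic $T_0\in I$ and an integer $k>20C$ with $T_0+k\eps+n\lambda\in I$. Theorem \ref{thm:rank} applies at each of the times $T_0,T_0+\eps,\dots,T_0+(k-1)\eps$. By (c), $\sigma$ increases by at least $D-1$ at each step. By (b) and the bound on the degrees, the total increase is at most $D(\Lambda k\eps+2C)$. Hence
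\[
D-1\leq D\Big(\frac25+\frac{2C}k\Big),\qquad\text{with }\ \frac25+\frac{2C}k<\frac12 .
\]
So $D\leq1$. By the universal coefficient theorem, the slow part over $\Q$ also has dimension at most one.

Let $x$ be a slow visible orbit of period $a\in I$. By (H4), $\dim\SH(x;\Q)\geq2$. The slow part of the cone in (H1) has dimension at most two. So $x$ is the only such orbit of period $a$, and $\CH(x)$ is $\Q$ in a single degree $\mu$. Moreover, the slow parts at $a-$ and $a+$ are both one-dimensional and lie in the cluster of $x$, and the map between them is zero. Thus
\[
\{d(a-)+1,\,d(a+)\}=\{\mu,\,\mu+1\}.
\]
Over $\F_p$ the slow parts have the same degrees and the cone is at least as large, so the map is zero there too. By (c), $d(a+)>d(a-)$. Therefore $d(a-)=\mu-1$ and $d(a+)=\mu+1$.

At all other points of $I$ the slow part over $\Q$ does not change. For large $L$, the interval $I$ contains the period of some $x_*^l$ with $l\equiv1\pmod q$, and this orbit is visible by Lemma \ref{lem:iter}. So the slow part is one-dimensional throughout $I$. By (b), it stays in the cluster of $x_*$.
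\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}(i)}
Let $x$ be any slow visible orbit. A sufficiently long interval from Proposition \ref{prop:one} contains the periods of odd admissible iterates of both $x$ and $x_*$. By Lemma \ref{lem:iter}, $\CH(x)$ is one-dimensional, its degree $\mu$ has the parity of $n+1$, and $\rho(x)=\rho(x_*)\leq2\nu$.

Let $a=\cA(x)$. The dimension of $\bigoplus_{\cA(y)=a}\CH_\mu(y)$ is the number of bars of $\CH^t$ which have degree $\mu$ and begin at $a$, or have degree $\mu-1$ and end at $a$. Suppose that one of these bars is finite. By (H5), its other endpoint is the period, at least $a/\lambda$, of an orbit $y$ with $\CH_{\mu\pm1}(y)\neq0$. By parity, $y$ is fast. Hence
\[
\Lambda a/\lambda-n+1\leq\mu+1\leq2\nu a+n,
\]
and \eqref{eq:constants} gives $a<a_*:=1/(9n^2\nu)$.

So if $a\geq a_*$, there is exactly one such bar and it is infinite. Then $\mu=n-1+2k$ and $a=c_k\geq1/\nu$ for some $k$, and no other orbit of period $a$ has homology in degree $\mu$.

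The case $a<a_*$ cannot occur. The orbit $x$ has at most $n-1$ conjugate pairs of multipliers on the unit circle. So among the first $n$ odd primes there is one, $\ell$, all of whose powers are admissible for $x$, and $\ell\leq(n+1)^2$. All iterates $x^{\ell^j}$ are slow and visible. The first of them with period at least $a_*$ would have period less than $(n+1)^2a_*\leq1/(4\nu)$, which we have just excluded.

We have obtained an injection $x\mapsto k$ from the set of slow visible orbits to $\N$. It is onto. Indeed, the homology of a fast orbit of period $c_k\geq k/\nu$ lies in degrees at least $\Lambda k/\nu-n+1>n-1+2k$, so the $k$th infinite bar begins at a slow orbit. Finally, the common ratio is positive because the degrees tend to infinity. \qed

\subsection{Proof of Theorem \ref{thm:structure}(ii)}
The numbers $l/\nu_j$ divide $[0,1]$ into at most $\nu$ intervals. Pick $t\in(0,1)$ at distance more than $1/(3\nu)$ from all of these numbers; then $1-t$ has the same property. By (H5), no $c_k$ lies within $1/(4\nu)$ of $t$ or of $1-t$, and
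\begin{equation}
\label{eq:count}
\#\{k\mid c_k<t\}+\#\{k\mid c_k<1-t\}=\sum_j\big(\lfloor\nu_jt\rfloor+\lfloor\nu_j(1-t)\rfloor\big)=\nu-n .
\end{equation}

Let $Q$ be divisible by $ql$ for all positive integers $l\leq2/\min a_i$. Choose $0<\eta<\delta$ so that $2\eta$ is smaller than every positive element of $a_i\Z+a_j\Z$ whenever $a_i/a_j\in\Q$. Consider the times $T$ for which there are integers $K_i\in Q\N$ with
\[
|K_ia_i-T|<\eta\quad\text{for all } i .
\]
They are return times of a linear flow on a torus, so they occur with bounded gaps. Hence there is such a $T$ with $[T-2,T+2]$ inside an interval from Proposition \ref{prop:one}. Perturbing $t$, we may assume that $T-t$, $T-t+\eps$ and $T-t+\lambda$ are not in $\cS$.

We count the slow visible orbits with period in $(T-t,\,T-t+\lambda)$ in two ways. Any orbit with period in this window is $\gamma_i^{K_i+l}$ with $|l|a_i\leq2$. If $l\neq0$, it is an iterate of $\gamma_i^{|l|}$ of order congruent to $\pm1$ modulo $q$. By Lemma \ref{lem:iter} and part (i), it is slow and visible exactly when $\gamma_i^{|l|}=x_k$ for some $k$. Its period is then within $\eta$ of $T\pm c_k$, with the sign of $l$. By \eqref{eq:count}, the window contains exactly $\nu-n$ slow visible orbits with $l\neq0$.

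The same description shows that no slow visible orbit has period in $[T-t,\,T-t+\eps]$, since $\eps+\eta<1/(4\nu)$. So the slow class over $\Q$ at time $T-t$ survives to time $T-t+\eps$. Corollary \ref{cor:shift} and the separation of the clusters now give
\[
d(T-t+\lambda)=d(T-t)+2\nu .
\]
By Proposition \ref{prop:one}, the window contains exactly $\nu$ slow visible orbits, and their periods are distinct.

Therefore exactly $n$ of the orbits $\gamma_i^{K_i}$ are slow and visible, and they are iterates of $n$ different simple orbits. Their periods $K_ia_i$ are distinct and differ by less than $2\eta$. By the choice of $\eta$, the corresponding periods $a_i$ are pairwise incommensurable. \qed

\subsection{Proof of Theorem \ref{thm:main}}
\label{sec:last}
For the round ball, take all $\nu_j=1$ in Theorem \ref{thm:structure} and rescale $\alpha$. In general, let $E=\{H_E\leq1\}$ with $H_E=\pi\sum\kappa_j|z_j|^2$. By Dirichlet's theorem, for every $\eta>0$ there is $s>0$ such that each $s\kappa_j$ is within $\eta$ of a positive integer $\nu_j$. For small $\eta$ we then have
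\[
|sH_E/H_0-1|\leq\eta/\min\nu_j\leq C_E\,\eta/\nu,
\]
where $C_E$ depends only on $E$. Choose $\eta$ so that $C_E\,\eta<1/(400n^4)$. Then the right-hand side is less than $\delta/4$. If $\delta_E$ is small enough, a constant multiple of any form $\alpha$ as in Theorem \ref{thm:main} satisfies $1<\alpha/\alpha_0<1+\delta$. Either $\alpha$ has infinitely many simple closed orbits, or Theorem \ref{thm:structure}(ii) applies. \qed

\end{document}
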